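\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage, hyperref}
\title{Finitely axiomatizable fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{warning}{Warning}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lring}{\mathcal{L}_{\mathrm{ring}}}
\newcommand{\SXF}{\mathrm{SXF}}
\newcommand{\Abs}{\mathrm{Abs}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Frac}{\operatorname{Frac}}
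\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\begin{abstract}
If $\Theta$ is a computably enumerable list of conditions on which integer polynomials have roots, then there is a single sentence in the language of rings whose models are fields of characteristic $0$, and whose completions correspond to the algebraic extensions of $\Qq$ satisfying $\Theta$. From this we obtain (1) an infinite field whose complete theory is finitely axiomatizable, answering questions of Kaplan and Tyrrell, (2) a description of the algebraic parts of such fields in characteristic $0$, and (3) finitely axiomatized theories of fields in every computably enumerable Turing degree. Our fields are variants of the curve-excluding fields of Johnson and Ye, in which the excluded curves encode a computation that checks the axioms of the field.
\end{abstract}

\maketitle

\section{Introduction}

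\subsection{Motivation}
The classical complete theories of infinite fields are all given by axiom schemata. Algebraically closed, real closed and $p$-adically closed fields need axioms about polynomials of arbitrarily high degree, and pseudofinite fields need axioms about curves of arbitrarily high degree. Say that a field is \emph{finitely axiomatizable} if its complete theory in the language of rings $\Lring$ is equivalent to one sentence. Finite fields have this property.

\begin{question}\label{q1}
Is any infinite field finitely axiomatizable?
\end{question}

This folklore question was posed explicitly by I.~Kaplan at Oberwolfach in 2016; see \cite[Problem 1.1]{Tyr1}. A finitely axiomatized complete theory is decidable, so a weaker question is the following \cite[Problem 1.2]{Tyr1}, \cite[Problem 1.3]{Tyr2}.

\begin{question}\label{q2}
Is there a decidable, finitely axiomatized theory of fields with an infinite model?
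\end{question}

Earlier work has pointed towards negative answers. A field is \emph{finitely undecidable} if every finitely axiomatized subtheory of its theory is undecidable. Ziegler \cite{Zie} proved this for algebraically closed, real closed and $p$-adically closed fields, and Shlapentokh and Videla \cite{SV} extended his method. Tyrrell \cite{Tyr1,Tyr2} proved it for separably closed fields, for many fields with a definable henselian valuation, and for all PAC and PRC fields. He also showed that no bounded P$p$C field is finitely axiomatizable. Fields interpreting arithmetic are finitely undecidable as well. Thus the familiar tame fields and the familiar wild fields are both unsuitable.

Johnson and Ye \cite{JY} found a new source of decidable fields. They fix a curve $C$ of genus at least $2$ and study the fields that are existentially closed subject to $C$ having no points. These fields form an elementary class because rational maps into $C$ have bounded complexity. They need not be \emph{large}: a smooth curve over them can have a finite, non-empty set of points. Szachniewicz and Ye \cite{SY} study the same construction for other varieties.

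We apply this idea to a family of curves, excluding some members and not others. The pattern of excluded members makes certain functions definable in the pure field. We use these functions to lay out the computation of a Turing machine, which runs through the axioms of the field itself and checks each one.

\begin{theorem}[{= Corollary~\ref{cor:main}}]
There is a finitely axiomatizable field of characteristic $0$. In particular, Questions~\ref{q1} and \ref{q2} have positive answers.
\end{theorem}

\subsection{The theory $\SXF$ in general}
For a field $K$ of characteristic $0$, let $\Abs(K)$ be its \emph{algebraic part}, the subfield of elements algebraic over $\Qq$. A \emph{root condition} is a Boolean combination of sentences $\exists x\; f(x)=0$ with $f \in \Zz[X]$ non-zero. Its truth in $K$ depends only on $\Abs(K)$.

\begin{theorem}[{= Theorem~\ref{thm:ring}}]
Let $\Theta$ be a computably enumerable set of root conditions. There is an $\Lring$-sentence $\sigma_\Theta$ with the following properties.
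\begin{enumerate}
\item Every model of $\sigma_\Theta$ is a non-large field of characteristic $0$.
\item The algebraic parts of the models are exactly the algebraic extensions of $\Qq$ satisfying $\Theta$.
\item Two models are elementarily equivalent if and only if their algebraic parts are isomorphic.
\end{enumerate}
\end{theorem}

It follows that computability is the only constraint on the algebraic part of a finitely axiomatizable field of characteristic $0$.

\begin{corollary}[{= Corollary~\ref{cor:main}}]
An algebraic extension $K_0/\Qq$ is the algebraic part of a finitely axiomatizable field if and only if the set of integer polynomials with a root in $K_0$ is decidable.
\end{corollary}

For example, $K_0$ can be a number field, $\Qq^{\alg}$, or $\Qq^{\alg}\cap\mathbb{R}$. Hanf \cite{Hanf} constructed finitely axiomatized theories of every computably enumerable degree. We can now find such theories among theories of pure fields.

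\begin{corollary}[{= Corollary~\ref{cor:degrees}}]
Every computably enumerable Turing degree is the degree of a consistent, finitely axiomatized theory of fields of characteristic $0$.
\end{corollary}

The sentence $\sigma_\Theta$ comes from a model complete theory $\SXF_\Theta$ of ``self-checking curve-excluding fields,'' in a language with ten additional unary functions.

\begin{warning}
We claim model completeness only in this larger language. The additional functions turn out to be $0$-definable in the pure field, so the results stated above involve neither extra symbols nor parameters.
\end{warning}

Several ingredients have precedents. From \cite{JY} we take the axiomatization by bounded rational maps, the use of Weil restriction to control finite extensions, and the classification of completions by amalgamation. Coding a relation by the existence of points on curves in a family is used by Miller, Poonen, Schoutens and Shlapentokh \cite{MPSS}. Kleene \cite{Kle} and Craig and Vaught \cite{CV} showed how to replace a computable list of axioms by finitely many axioms in a larger language. Hanf \cite{Hanf} and Peretyat'kin \cite{Per} used Turing machines on grids to control the completions of finitely axiomatized theories. Our use of the recursion theorem resembles its use for tilings in \cite{DRS}.

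The difficulty in combining these ideas is that the machine has no sort of its own. Its cells are field elements, so the axioms that it checks must also say everything about the machine. Lemma~\ref{lem:closing} is a counting argument showing that this does not lead to an infinite regress.

\subsection*{Conventions}
We write c.e.\ for ``computably enumerable'' and e.c.\ for ``existentially closed,'' and $\Nn$ contains $0$. The \emph{degree} of an element of a one-variable function field over an algebraically closed field is the degree of its divisor of poles. Standard model theory, including Robinson's test and the existence of e.c.\ structures, can be found in \cite[Chapter 8]{Hod}.

\section{Construction of the theory}\label{sec:construction}

Fix a c.e.\ set $\Theta$ of root conditions. Let $\cL$ be $\Lring$ together with the set of unary function symbols
\[
\Lambda=\{\pi_1,\pi_2,\ r_0,r_1,r_2,r_3,r_4,\ W,S,\chi\}.
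\]
The $\pi_i$ will decode pairs, the $r_i$ will be registers, $W$ and $S$ will move west and south in a grid, and $\chi$ will color the grid. We write $\bar r=(r_0,\ldots,r_4)$, and we fix distinct positive integers $\nu_g$ for $g\in\Lambda$. An \emph{$\cL$-field} is an expansion of a field to $\cL$ in which $g(0)=0$ for every $g \in \Lambda$.

\begin{theorem}\label{thm:exist}
There is a finitely axiomatized, model complete theory $\SXF_\Theta$ of $\cL$-fields of characteristic $0$, such that the algebraic parts of its models are exactly the algebraic extensions of $\Qq$ satisfying $\Theta$.
\end{theorem}

In this section we define the theory, build models, and show that finitely many axioms suffice. One proposition about curves is postponed to Section~\ref{sec:curves}, and model completeness is proved in Section~\ref{sec:mc}.

\subsection{The curves}
Choose a set $\Xi$ of nine integers, with $0\in\Xi$, whose four-element subsets have pairwise distinct $j$-invariants. This is possible because the condition on $j$-invariants is a non-empty Zariski open condition, invariant under translation. For a field $K$ of characteristic $0$ and $a=(a_0,a_1,a_2)\in K^3$, put
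\[
F(X)=\prod_{\xi\in\Xi}(X-\xi),\qquad G_a(X)=X^3+a_2X^2+a_1X+a_0 .
\]
Call $a$ \emph{admissible} if $FG_a$ is squarefree. In that case
\[
C_a:\quad y^2=F(x)G_a(x),\quad y\neq 0
\]
is a smooth, geometrically integral affine curve of genus $5$. Say that $K$ \emph{excludes} $a$ if $a$ is admissible and $C_a(K)=\varnothing$. If $K$ excludes $a$ and $Z$ is a geometrically integral $K$-variety, then $K(Z)$ excludes $a$ unless there is a dominant rational map $Z\dashrightarrow C_a$ over $K$. In particular, exclusion is preserved by purely transcendental extensions.

A \emph{$(d,\delta)$-presentation} of a finitely generated regular extension $E/K$ is an identification
\[
E=\Frac\big(K[s_1,\ldots,s_d,z]/(P)\big),
\]
where $P$ is absolutely irreducible, monic in $z$, and of total degree at most $\delta$. Every such extension has a presentation. An element of $E$ has \emph{complexity at most $m$} if it equals $U/V$ for some $U\in K[\bar s,z]$ and $0 \ne V\in K[\bar s]$ of total degree at most $m$.

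\begin{proposition}\label{prop:curves}
Let $K$ be a field of characteristic $0$.
\begin{enumerate}
\item If $a,a'\in K^3$ are distinct and admissible, there is no dominant rational map $C_a\dashrightarrow C_{a'}$.
\item Let $s$ be transcendental over $K$, let $b,\nu\in K$, and let $c\in K^\times$. Then $K(s)$ excludes $(s,b,\nu)$ and $(c,s,\nu)$.
\item Let $E/K$ have a $(d,\delta)$-presentation, and let $a\in E^3$ be admissible with coordinates of complexity at most $\delta$. Then the coordinates of every point of $C_a(E)$ have complexity at most $B(d,\delta)$, where $B$ is a computable function independent of $K$.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{sec:curves}.

\subsection{Programs}
A \emph{state} in an $\cL$-field $M$ is a tuple $u=(u_0,\ldots,u_4)\in M^5$. An \emph{instruction} is one of the following finitely many relations between an old state $u$ and a new state $u'$.
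\begin{itemize}
\item A \emph{guess}: for a specified $i \ne 0$, the entry $u_i'$ is arbitrary, and the other entries are unchanged.
\item A \emph{call}: for specified $i\neq 0$, $l$, and $g\in\Lambda$, we have $u_i'=g(u_l)$, and the other entries are unchanged.
\item A \emph{test}: $u'=u$, and a specified equation $u_i=u_l$, $u_i+u_l=u_m$ or $u_iu_l=u_m$ holds.
\end{itemize}
The test $u_0=u_0$ is called \emph{skip}. Every instruction preserves $u_0$, and every instruction holds when $u=u'=0$. A \emph{program} $w$ is a non-empty finite sequence of instructions, and $|w|$ is its length. A \emph{run} of $w$ is a sequence of states obeying the instructions in order.

Say that $M$ \emph{has pairs} if for all $a,b\in M$ there is $c\ne 0$ with $\pi_1(c)=a$ and $\pi_2(c)=b$.

\begin{lemma}\label{lem:program}
From a $\forall\exists$-sentence $\alpha$ of $\cL$ one can compute a program $w_\alpha$ such that the following hold in every $\cL$-field $M$ with pairs, of any characteristic.
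\begin{enumerate}
\item Whether $w_\alpha$ has a run starting at $u$ depends only on $u_0$.
\item $M\models\alpha$ if and only if $w_\alpha$ has a run starting at every state.
\end{enumerate}
\end{lemma}

\begin{proof}
In a field, inequations can be removed by introducing inverses, and disjunctions by taking products. After naming subterms, we may therefore assume that $\alpha$ is $\forall\bar x\exists\bar y\,\theta$, where $\theta$ is a conjunction of equations
\[
v+v'=v'',\qquad vv'=v'',\qquad g(v)=v',\qquad v=1
\]
between variables. Take two new variables $x,y$. Replace each equation $v=1$ by $xv=x$, and then substitute $\pi_1\pi_2^i(x)$ for $x_i$ and $\pi_1\pi_2^i(y)$ for $y_i$. Call the result $\psi(x,y)$. Every finite tuple is coded in this way by a non-zero element, and $\psi(0,0)$ is true. Hence $\alpha$ is equivalent in $M$ to $\forall x\exists y\,\psi(x,y)$.

The program regards $u_0$ as $x$ and begins by guessing $y$ into $u_1$. For each equation of $\psi$, it evaluates the relevant unary terms into $u_2,u_3,u_4$ by calls, and then performs a test. It has a run starting at $u$ exactly when $M\models\exists y\,\psi(u_0,y)$.
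\end{proof}

\subsection{Colorings}
Let $e$ be a natural number, to be chosen later. Let $\alpha_1,\alpha_2,\ldots$ be the $\forall\exists$-sentences of $\cL$ whose codes lie in the $e$th c.e.\ set, in order of enumeration, and let $w_k=w_{\alpha_k}$. For now this list may be finite.

From $e$ we can construct a Turing machine that runs forever on a tape indexed by $\Nn$, starting on square $0$ of a blank tape, and behaves as follows. It has a special internal state for \emph{announcing} each instruction and a special \emph{checkpoint} state. These are entered only when the head is on square $0$. For $k=1,2,\ldots$ in turn, the machine computes $w_k$, waits at least $2(|w_1|+\cdots+|w_k|)$ steps, enters the checkpoint state once, and announces the instructions of $w_k$ in order. Any two announcements are at least three steps apart.

Let $h_0<h_1<\cdots$ be the checkpoint times. Then nothing is announced up to time $h_0$, the announcements between $h_{k-1}$ and $h_k$ spell out $w_k$, and
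\begin{equation}\label{eq:slow}
|w_1|+\cdots+|w_k|\le h_{k-1}/2 .
\end{equation}

A \emph{color} is either a possible content of a tape square (a symbol, together with the internal state if the head is there) or one further color called \emph{void}. We identify the colors with integers $1,\ldots,q$. The content of a square at the next time is given by a \emph{local rule} from the present contents of the square and its neighbors. There is one rule with three inputs, and one with two inputs for square $0$. On impossible non-void inputs we give the rules arbitrary non-void values. A color containing an announcing state \emph{carries} the announced instruction, and every other non-void color carries skip.

A \emph{shape} is either a \emph{full} shape $I\times J$ with $I,J\in\{\Nn,\Zz\}$, or a \emph{truncated} shape $\Nn\times\{0,\ldots,h_k\}$. A position $(i,t)$ is on the \emph{wall} if its western neighbor $(i-1,t)$ is outside the shape, and on the \emph{floor} if its southern neighbor $(i,t-1)$ is outside the shape. A \emph{corner} is on both.

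\begin{definition}
A coloring of a shape is \emph{legal} if the following hold.
\begin{itemize}
\item[(C1)] A corner is colored by the initial content of square $0$, and all other floor positions are blank.
\item[(C2)] Suppose $(i,t)$ is not on the floor, and those of $(i-1,t-1)$, $(i,t-1)$, $(i+1,t-1)$ which belong to the shape are non-void. Then the color of $(i,t)$ is obtained from theirs by the local rule.
\item[(C3)] Among three consecutive wall positions, at most one carries a call.
\end{itemize}
A position is \emph{active} if it is non-void, on the wall, and not on the floor. A legal coloring is \emph{finitary} if its shape is truncated, or its shape is $\Zz\times\Nn$, or its shape is $I\times\Zz$ and all but finitely many positions are void.
\end{definition}

A shape with a floor has exactly one legal coloring. On $\Nn\times\Nn$ this is the space-time diagram of the machine. A finitary coloring therefore has a finite description and only finitely many active positions. The descriptions can be enumerated uniformly in $e$.

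\subsection{Premodels and blueprints}
An element $c$ of an $\cL$-field is a \emph{cell} if $\chi(c)\neq0$.

\begin{definition}
A \emph{premodel} is an $\cL$-field $M$ of characteristic $0$ satisfying the following.
\begin{itemize}
\item[(P1)] $M\models\Theta$, and every $g\in\Lambda$ vanishes on $\Abs(M)$.
\item[(P2)] If $g\in\Lambda$ and $g(c)\ne0$, then $M$ excludes $(c,g(c),\nu_g)$.
\item[(P3)] $W$ and $S$ vanish off the cells. The cells are partitioned into \emph{sheets}. Each sheet can be identified with a shape so that $\chi$ is a legal coloring, and $W$ and $S$ send a position to its western and southern neighbor respectively, or to $0$ if that neighbor is outside the shape.
\item[(P4)] If $c$ is an active cell, then the instruction carried by $\chi(c)$ holds with old state $\bar r(S(c))$ and new state $\bar r(c)$.
\end{itemize}
A premodel is \emph{full} if all its sheets have full shapes.
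\end{definition}

Any algebraic extension of $\Qq$ satisfying $\Theta$ becomes a premodel when all functions in $\Lambda$ are set to zero. In an extension of premodels, a full sheet remains a sheet, while a truncated sheet can only grow upward, keeping its corner. Hence a union of a chain of premodels is a premodel. Call a premodel \emph{generic} if it is e.c.\ in every premodel that extends it and has the same algebraic part. By the usual chain construction, every premodel extends to a generic one with the same algebraic part.

We next introduce finite descriptions of extensions.

\begin{definition}
Let $M$ be a premodel. A \emph{blueprint} over $M$ consists of the following data:
\begin{itemize}
\item a finitely generated regular field extension $E/M$;
\item for each $g\in\Lambda$, a partial function $g$ on $E$ that extends the given function on $M$ and is defined at only finitely many other points;
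\item finitely many \emph{charts}. A chart consists of a finitary coloring $\kappa$ of a shape $Q$, a finitely supported function $\rho:Q\to E^5$, and an assignment of \emph{occupants} in $E\setminus M$ to finitely many positions of $Q$. No element occupies two positions, whether in one chart or in different charts.
\end{itemize}
These data must satisfy three conditions.
\begin{itemize}
\item[(B1)] If $c$ occupies $p$, then $\chi(c)=\kappa(p)$ and $\bar r(c)=\rho(p)$. Moreover, $W(c)$ is $0$ if $p$ is on the wall, is the occupant of the western neighbor of $p$ if there is one, and is undefined otherwise. The analogous condition holds for $S$. If $c\in E\setminus M$ occupies no position, then each of $\chi(c),W(c),S(c)$ is $0$ or undefined.
\item[(B2)] At each active position $p$, the instruction carried by $\kappa(p)$ holds with old state $\rho(p-(0,1))$ and new state $\rho(p)$. For a call, this includes the requirement that the function value is defined.
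\item[(B3)] If $c\in E$ and $g(c)$ is defined and non-zero, then $E$ excludes $(c,g(c),\nu_g)$.
\end{itemize}
\end{definition}

Note that (B3) applies also to every $c\in M$.

\begin{lemma}\label{lem:realize}
Given a blueprint over $M$, there is a premodel $N\supseteq M$, purely transcendental over $E$, whose functions extend the partial functions of the blueprint.
\end{lemma}

\begin{proof}
Adjoin to $E$ an independent indeterminate for each unoccupied position of each chart. Make each chart into a sheet, with $\chi=\kappa$, with $\bar r=\rho$, and with $W,S$ as in (P3). By (B1), this is compatible with the partial functions. Set all remaining values to $0$.

We have $\Abs(N)=\Abs(M)$, so (P1) holds. Condition (P3) holds by construction, and (P4) follows from (B2). For values already defined in the blueprint, (P2) follows from (B3), as $N/E$ is purely transcendental. Any other non-zero value $g(c)=b$ is of one of two kinds. Either $c$ is an indeterminate and $b$ lies in the field generated by $E$ and the other indeterminates, or $c\in E\setminus M$ and $b$ is an indeterminate. Both kinds are covered by Proposition~\ref{prop:curves}(2).
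\end{proof}

The following condition on a premodel $M$ is our counterpart of the density axiom in \cite[Proposition 2.5]{JY}.
\begin{itemize}
\item[(E)] For every blueprint over $M$ and every finitely generated $M$-subalgebra $A\subseteq E$, there is an $M$-algebra homomorphism $\varphi:A\to M$ such that $g(\varphi(c))=\varphi(b)$ whenever $b,c\in A$ and $g(c)=b$ in the blueprint.
\end{itemize}

\begin{lemma}\label{lem:schema}
There is a set of $\forall\exists$-sentences, c.e.\ uniformly in $e$, which a premodel satisfies if and only if it satisfies \textup{(E)}. Every generic premodel satisfies these sentences.
\end{lemma}

\begin{proof}
Given a blueprint and $A$, choose distinct elements $\varepsilon_1,\ldots,\varepsilon_n \in E$ that include generators of $A$, the arguments outside $M$ of the partial functions, the values at those arguments, and all entries of values of the functions $\rho$. Choose a $(d,\delta)$-presentation of $E$ in which $\varepsilon_i=U_i/V$, with a common denominator $V \in M[\bar s]$ and all degrees at most $\delta$.

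The \emph{format} of these data consists of $d,\delta,n$, the set of $i$ with $\varepsilon_i\in M$, the finite table of new function values, and the charts, with each $\varepsilon_i$ replaced by its index. Formats are finite objects, enumerable uniformly in $e$. The remaining information is a tuple $\bar m$ from $M$, listing the coefficients of $P,U_i,V$ and those $\varepsilon_i$ which lie in $M$.

For each format we can compute a universal formula $\theta(\bar m)$ saying that $\bar m$ describes a blueprint of that format. Indeed, absolute irreducibility of $P$ is a first-order condition in $M^{\alg}$. So is any ring equation among the $\varepsilon_i$ and elements of $M$, since it amounts to divisibility by $P$. So is the condition $\varepsilon_i\notin M$, since $E/M$ is regular and it therefore says that $P$ divides $U_i-\lambda V$ for no $\lambda\in M^{\alg}$. By effective quantifier elimination for algebraically closed fields, all these conditions are quantifier-free. A call in (B2) either consults the table or applies a function of $M$ to an entry of $\bar m$. Thus everything except (B3) is quantifier-free.

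By Proposition~\ref{prop:curves}(3), for admissible $a$ of complexity at most $\delta$, the statement $C_a(E)=\varnothing$ can be expressed by universally quantifying over the coefficients of a possible point. Condition (B3) concerns finitely many triples from the table, together with the triples $(c,g(c),\nu_g)$ for $c\in M$. The latter have complexity $0$ and are handled by one more universal quantifier. This gives $\theta$.

The sentence associated with the format is
\[
\forall\bar m\Big(\theta(\bar m)\to\exists\bar s,z\ \Big(P(\bar s,z)=0\ \wedge\ V(\bar s)\ne0\ \wedge\ \bigwedge g\Big(\frac{U_i(\bar s,z)}{V(\bar s)}\Big)=\frac{U_l(\bar s,z)}{V(\bar s)}\Big)\Big),
\]
where the conjunction runs over the entries $g(\varepsilon_i)=\varepsilon_l$ of the table. It can be put in $\forall\exists$ form. A witness $(\bar s,z)$ is the same thing as an $M$-algebra homomorphism $M[\bar s,z,1/V]/(P)\to M$ respecting the table. This algebra is finitely generated and contains $A$, and function values at elements of $M$ are respected automatically. Hence the sentences together are equivalent to (E).

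Finally, the generators $\bar s,z$ of $E$ are themselves a witness in the premodel $N$ of Lemma~\ref{lem:realize}. If $M$ is generic, it is e.c.\ in $N$, so it also contains a witness.
\end{proof}

\subsection{The axioms}
Let $\Phi(e)$ be the following finite list of axioms.
\begin{itemize}
\item[(A1)] The structure is an $\cL$-field with pairs, in which $0,1,\ldots,q$ are distinct and include all values of $\chi$.
\item[(A2)] $W$ and $S$ vanish off the cells, and their non-zero values are cells. Each cell $c$ has a unique $W$-preimage $c^{\rightarrow}$ and a unique $S$-preimage $c^{\uparrow}$. These satisfy
\[
(c^{\rightarrow})^{\uparrow}=(c^{\uparrow})^{\rightarrow},\qquad W(c)=0\Rightarrow W(c^{\uparrow})=0,\qquad S(c)=0\Rightarrow S(c^{\rightarrow})=0.
\]
\item[(A3)] Conditions (C1)--(C3) and (P4) hold at all cells. Here ``on the wall'' means $W(c)=0$, ``on the floor'' means $S(c)=0$, and neighbors are found using $W$, $S$ and $\rightarrow$.
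\item[(A4)] For every $x$ there is a cell $c$ with $W(c)=S(c)=0$ and $r_0(c)=x$.
\end{itemize}
Let $\Ax(e)$ consist of the following sentences, written in $\forall\exists$ form:
\begin{itemize}
\item the sentences expressing characteristic $0$, (P1), and (P2);
\item for distinct $(i,t),(i',t')\in\Nn^2$, the \emph{freeness} axiom
\[
\forall c\ \big(W^iS^t(c)=W^{i'}S^{t'}(c)\to W^iS^t(c)=0\big);
\]
\item the sentences of Lemma~\ref{lem:schema}.
\end{itemize}

The set $\Ax(e)$ is c.e.\ uniformly in $e$. By Kleene's recursion theorem, there is an $e$ such that the $e$th c.e.\ set is exactly the set of codes of members of $\Ax(e)$. \emph{We fix this $e$ for the rest of the paper.} Thus
\[
\Ax(e)=\{\alpha_1,\alpha_2,\ldots\}.
\]
This set is infinite, so all the checkpoints $h_k$ exist. Define
\[
\SXF=\SXF_\Theta=\Phi(e)\cup\Ax(e).
\]

\begin{proposition}\label{prop:finite}
The finite set $\Phi(e)$ axiomatizes $\SXF$.
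\end{proposition}

\begin{proof}
Let $M\models\Phi(e)$ and $x\in M$. Take $c$ as in (A4), and let $c_{i,t}$ be obtained from $c$ by applying $\rightarrow$ $i$ times and $\uparrow$ $t$ times. By (A2), $W(c_{i,t})$ is $c_{i-1,t}$ if $i>0$ and is $0$ if $i=0$, and similarly for $S$. By (C1), (C2) and induction on $t$, the colors $\chi(c_{i,t})$ form the space-time diagram of the machine. By (P4), every state $\bar r(c_{0,t})$ has zeroth entry $x$, and the states with $h_{k-1}\le t\le h_k$ form a run of $w_k$ padded with skips. Since $x$ was arbitrary, Lemma~\ref{lem:program} gives $M\models\alpha_k$ for every $k$.
\end{proof}

\begin{proposition}\label{prop:models}
Every model of $\SXF$ is a full premodel satisfying \textup{(E)}.
\end{proposition}

\begin{proof}
We only need to find the sheets. The commuting injections $\rightarrow$ and $\uparrow$ give an action of $\Nn^2$ on the cells. By freeness, distinct elements of $\Nn^2$ take any given cell to distinct cells. Call two cells equivalent if they have a common translate. Each class then embeds in $\Zz^2$ as a set $Q$ closed under moving east and north, with $\rightarrow$ and $\uparrow$ acting as the unit translations.

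A cell satisfies $W(c)=0$ exactly when its western neighbor is not in $Q$. If this happens at $(i,t)$, then by (A2) it happens at $(i,t')$ for all $t'\ge t$. Since $Q$ is closed under moving east and north, it has no point to the west of column $i$. Thus one can always move west in $Q$ unless one is in a leftmost column. Similarly, one can always move south unless one is in a lowest row. So $Q$ is a translate of a full shape.
\end{proof}

\begin{proposition}\label{prop:generic}
Every generic premodel satisfies $\SXF$. Consequently, every premodel extends to a model of $\SXF$ with the same algebraic part.
\end{proposition}

\begin{proof}
Let $M$ be generic. Then $M\models\Ax(e)$ by Lemma~\ref{lem:schema} and the definition of a premodel.

We use the following construction three times. Adjoin independent indeterminates to $M$, prescribe some function values at the indeterminates, and set all other new values to $0$. Each prescribed value will be an element of $M$ or a different indeterminate. Then (P1) is preserved, and so is (P2), by Proposition~\ref{prop:curves}(2). If (P3) and (P4) also hold, then $M$ is e.c.\ in the result.

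First, given $a,b\in M$, adjoin one indeterminate $c$ with $\pi_1(c)=a$ and $\pi_2(c)=b$. This shows that $M$ has pairs, so (A1) holds.

Second, given $x\in M$, adjoin a sheet of shape $\Nn\times\{0,\ldots,h_0\}$ with state $(x,0,0,0,0)$ along its wall. All its active cells carry skip, so (P4) holds. This shows that $M$ satisfies (A4).

Third, suppose $M$ has a truncated sheet, say with top row $h_{k-1}$. Let $c$ be the wall cell of this row. We already know that $M$ has pairs and satisfies $\alpha_k$. By Lemma~\ref{lem:program}, there is a run of $w_k$ in $M$ starting at $\bar r(c)$. Extend the sheet up to row $h_k$ using indeterminates, and put the states of this run, padded with skips, along the new part of the wall. No old function value changes, because $W$ and $S$ point west and south. The result is a premodel in which $c$ has an $S$-preimage. But $c$ has none in $M$, a contradiction.

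Thus $M$ is full, which gives (A2) and (A3).
\end{proof}

Propositions~\ref{prop:finite}--\ref{prop:generic} prove all of Theorem~\ref{thm:exist} except model completeness.

\section{Complexity bounds for rational points}\label{sec:curves}

Here we prove Proposition~\ref{prop:curves}, together with a lemma needed for amalgamation. All fields have characteristic $0$. The excluded curves need not be constant, so we use a direct ramification count, in the spirit of \cite{Mas}, in place of the bound in \cite[Section 3]{JY}.

\begin{lemma}\label{lem:height}
Let $\mathcal F$ be a one-variable function field of genus $\gamma$ over an algebraically closed field. Let $a\in\mathcal F^3$ be admissible, and put $H=\deg a_0+\deg a_1+\deg a_2$. If $(x,y)\in C_a(\mathcal F)$ and $x$ is non-constant, then
\[
5\deg x\le 4\gamma-4+10H .
\]
\end{lemma}

\begin{proof}
Let $n=\deg x$. The ramification indices of $x$ at the places above $\Xi$ add up to $9n$. An index $m\ge2$ satisfies $m\le 2(m-1)$. By Riemann--Hurwitz, the number of unramified places above $\Xi$ is therefore at least
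\[
9n-2(2\gamma-2+2n)=5n-4\gamma+4 .
\]
At such a place, lying above $\xi$ say, $F(x)$ has a simple zero, so $G_a(x)$ has odd order. Hence either some $a_i$ has a pole there, or $G_a(x)$ vanishes there and so does $G_a(\xi)$. There are at most $H$ places of the first kind. Each of the nine functions $G_a(\xi)$ is non-zero by admissibility and has degree at most $H$. So there are at most $9H$ places of the second kind.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curves}]
(1) A dominant rational map between curves of genus $5$ is birational, by Riemann--Hurwitz. By uniqueness of the hyperelliptic map, it induces a M\"obius transformation $\mu$ taking the roots of $FG_a$ onto those of $FG_{a'}$. There are six points of $\Xi$ which $\mu$ sends into $\Xi$. Since $\mu$ preserves $j$-invariants, it preserves each four-element subset of these six points. So it fixes all six and is the identity. Then $G_a=G_{a'}$, so $a=a'$.

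(2) We may assume that $K$ is algebraically closed. Let $a$ be either triple. As a polynomial in $s$, $G_a$ is linear with coprime coefficients in $K[X]$. By Gauss's lemma it is irreducible in $K(s)[X]$, so $a$ is admissible.

Suppose $(x,y)\in C_a(K(s))$. If $x\in K$, then $F(x)\neq0$, and in particular $x\ne0$. Then $F(x)G_a(x)$ is a polynomial of degree $1$ in $s$, which is not a square. So $x$ is non-constant, and Lemma~\ref{lem:height} with $\gamma=0$ and $H=1$ gives $\deg x=1$. Now $F(x)$ has nine simple zeros, and $G_a(x)$ has odd order at each. At least eight of them differ from $s=\infty$, and these must be zeros of $G_a(x)$. But $G_a(x)$ is non-zero of degree at most $4$.

(3) In this proof, ``bounded'' means bounded by a computable function of $d$ and $\delta$. Let $(x,y)\in C_a(E)$. Fix $i\le d$, and let $\Omega$ be the algebraic closure of $K(s_l:l\ne i)$. The algebra $\Omega(s_i)[z]/(P)$ is the product of the function fields of the components of a reduced plane curve of degree at most $\delta$, and $E$ embeds into each factor. Each factor has genus at most $\delta^2$. In each factor, $z$ and the coordinates of $a$ have degree at most $\delta^2$, by B\'ezout's theorem. By Lemma~\ref{lem:height}, $x$ has bounded degree in each factor. By the equation of $C_a$, so does $y$.

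Taking the trace from a factor to $\Omega(s_i)$ does not increase degree: the order of a pole of the trace is at most the sum of the orders of the poles above it. Hence the elements
\[
\Tr_{E/K(\bar s)}(vz^m),\qquad v\in\{1,x,y\},\quad 0\le m\le2\delta,
\]
have bounded degree as rational functions of $s_i$. This holds for every $i$, so in lowest terms their numerators and denominators have bounded total degree. The trace form is non-degenerate. Cramer's rule therefore expresses the coordinates of $x$ and $y$ in the basis $1,z,\ldots,z^{\deg_zP-1}$ as quotients of determinants of size at most $\delta$ in these traces. Thus $x$ and $y$ have bounded complexity.
\end{proof}

\begin{fact}[de Franchis--Severi; see \cite{Kani}]\label{fact:severi}
Over an algebraically closed field of characteristic $0$, a given integral curve dominates only finitely many curves of genus at least $2$, up to birational equivalence.
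\end{fact}

\begin{lemma}\label{lem:amalgam}
Let $K_1,K_2$ be fields with the same algebraic part $K_0$. Suppose $K_1$ excludes $a$, and $a_0\notin K_0$. Then $\Frac(K_1\otimes_{K_0}K_2)$ excludes $a$.
\end{lemma}

\begin{proof}
Otherwise there is a geometrically integral affine $K_0$-variety $Z$ with a dominant rational map $Z_\Omega\dashrightarrow C_a$, where $\Omega=K_1^{\alg}$. The set $Z(\Qq^{\alg})$ is dense in $Z_\Omega$, so it contains two points at which the map is defined and takes different values. Join them by an integral curve $D$ over $\Qq^{\alg}$. Then $D_\Omega$ dominates $C_a$. It therefore dominates $C_{\tau(a)}$ for every automorphism $\tau$ of $\Omega$ over $\Qq^{\alg}$. As $a_0$ is transcendental, there are infinitely many triples $\tau(a)$. This contradicts Proposition~\ref{prop:curves}(1) and Fact~\ref{fact:severi}.
\end{proof}

\section{Model completeness}\label{sec:mc}

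To apply (E) to an arbitrary extension, we must capture any finite part of the extension in a blueprint. A cell in this finite part may carry a call, whose argument may be another cell carrying a call, and so on. We show that a finite part can be completed at a cost of at most one new function value for every two already present, so that the process stops.

\begin{lemma}\label{lem:closing}
Let $M\subseteq N$ be full premodels with $N/M$ regular, and let $A_0\subseteq N$ be finite. Then there is a blueprint over $M$, with $A_0\subseteq E\subseteq N$, in which $g(c)$ is defined and agrees with $N$ for all $g\in\Lambda$ and $c\in A_0$.
\end{lemma}

\begin{proof}
Since $M$ is full, each sheet of $N$ is contained in $M$ or disjoint from $M$. A \emph{query} is a pair $(g,c)$ with $g\in\Lambda$ and $c\in N\setminus M$.

Let $\Delta$ be a finite set of queries. Form a graph as follows. Take as a vertex every cell $c$ such that $(g,c)\in\Delta$ for some $g\in\{W,S,\chi\}$. If $(g,c)\in\Delta$ with $g\in\{W,S\}$ and $g(c)\neq0$, also take $g(c)$ as a vertex and join it to $c$. Call the connected components \emph{clusters}. Each cluster is a finite connected set of positions in a sheet disjoint from $M$.

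For a cluster $Y$, let $n(Y)$ be the number of $(g,c)\in\Delta$ with $c\in Y$. Then $\sum_Y n(Y)\le|\Delta|$. Call $Y$ \emph{loaded} if $(r_i,c)\in\Delta$ for some $i$ and some $c\in Y$. Every cluster accounts for at least $\max(|Y|-1,1)$ queries about $W,S,\chi$. Therefore
\begin{equation}\label{eq:weight}
n(Y)\ge\max(|Y|,2)\qquad\text{if $Y$ is loaded.}
\end{equation}

Let $i_0$ and $t_0$ be the least values of $i$ and $t$ for $(i,t)\in Y$, and let $m$ be the greatest value of $i+t$. The \emph{triangle} of $Y$ is
\[
\{(i,t): i\ge i_0,\ t\ge t_0,\ i+t\le m\}.
\]
It contains $Y$ and lies in the sheet. Because $Y$ is connected, its horizontal and vertical diameters add up to at most $|Y|-1$. So the triangle has at most $|Y|$ rows. Define the \emph{shadow} of $Y$ by cases.
\begin{itemize}
\item[(a)] If $Y$ does not meet a floor, the shadow is the triangle of $Y$.
\item[(b)] If $Y$ meets the floor of a sheet $\Zz\times\Nn$, the shadow is the whole sheet.
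\item[(c)] If $Y$ meets the floor of a sheet $\Nn\times\Nn$, the shadow is $\Nn\times\{0,\ldots,h_k\}$, where $k$ is least with $h_k\ge|Y|$.
\end{itemize}
The shadow always contains the triangle. It follows that enlarging $Y$ can only enlarge its shadow.

Whenever an active cell $c$ in the shadow carries a call $u_i'=g(u_l)$ and $r_l(S(c))\notin M$, form the query $(g,r_l(S(c)))$. Let $D(Y)$ be the set of these queries.

\begin{claim}\label{claim:half}
If $Y$ is loaded, then $|D(Y)|\le n(Y)/2$.
\end{claim}

\begin{proof}[Proof of the claim]
In case (a), (C3) and \eqref{eq:weight} give $|D(Y)|\le\lceil n(Y)/3\rceil\le n(Y)/2$. In case (b) there is no wall. In case (c) with $k=0$ there are no calls. In case (c) with $k\geq 1$, we use \eqref{eq:slow} and the minimality of $k$:
\[
|D(Y)|\le|w_1|+\cdots+|w_k|\le h_{k-1}/2<|Y|/2\le n(Y)/2 . \qedhere
\]
\end{proof}

Put $\Delta_0=\Lambda\times(A_0\setminus M)$, and define
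\[
\Delta_{j+1}=\Delta_0\cup\bigcup\{D(Y): Y\text{ is a loaded cluster of }\Delta_j\}.
\]
If one set of queries contains another, then every loaded cluster of the smaller set lies in a loaded cluster of the larger. Hence the $\Delta_j$ increase. By Claim~\ref{claim:half}, $|\Delta_{j+1}|\le|\Delta_0|+|\Delta_j|/2$, so $|\Delta_j|\le2|\Delta_0|$ for all $j$. The sequence therefore stabilizes at a finite set $\Delta\supseteq\Delta_0$ which contains $D(Y)$ for each of its loaded clusters $Y$.

We build one chart for each cluster $Y$ of $\Delta$. In cases (b) and (c), take the shadow with its coloring from $N$. In case (a), if the sheet has shape $I\times J$, take the shape $I\times\Zz$, keep the colors on the triangle, and make all other positions void. This coloring is legal. There is no floor, and (C3) is inherited from $N$. If the hypothesis of (C2) holds at $(i,t)$, then the positions it mentions lie in the triangle. In particular $(i,t-1)$ and $(i+1,t-1)$ do, and hence so does $(i,t)$. Thus (C2) is also inherited from $N$. In all three cases the coloring is finitary, and its active positions are the active cells of the shadow.

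Let the elements of $Y$ occupy their own positions, and leave all other positions unoccupied. If $Y$ is not loaded, put $\rho=0$. If $Y$ is loaded, let $\rho$ agree with the registers of $N$ on $Y$, on the active cells of the shadow, and on their southern neighbors, and put $\rho=0$ elsewhere.

For $(g,c)\in\Delta$, define $g(c)$ as in $N$. Also define the values required by (B1). These agree with $N$, except possibly for the registers of unloaded clusters, which are now $0$ and which $\Delta$ does not mention. If $(W,c)\in\Delta$ and $W(c)\ne0$, then $W(c)$ is in the cluster of $c$, so (B1) does not require this value to be undefined. The same holds for $S$. If $(g,c)\in\Delta$ with $g\in\{W,S,\chi\}$ and $c$ is in no cluster, then $c$ is not a cell, so $g(c)=0$. Thus (B1) holds.

Let $E\subseteq N$ be generated over $M$ by $A_0$ and the finitely many elements used above. It is regular over $M$. For an unloaded cluster, (B2) holds because the zero state obeys every instruction. For a loaded cluster it follows from (P4) in $N$: the argument of each call either lies in $M$ or is covered by $D(Y)\subseteq\Delta$. Finally, every non-zero function value agrees with $N$, so (B3) follows from (P2) in $N$.
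\end{proof}

To obtain the regularity hypothesis, we use Weil restriction as Johnson and Ye do.

\begin{fact}[{\cite[Lemma 4.13]{JY}}]\label{fact:weil}
Let $K$ be a field of characteristic $0$, and let $C$ be a smooth, geometrically integral curve of genus at least $2$ over $K$ with $C(K)=\varnothing$. Let $K'/K$ be a proper finite extension and $Z$ a geometrically integral affine $K'$-variety. Then there is no dominant rational map $\Res_{K'/K}Z\dashrightarrow C$ over $K$.
\end{fact}

\begin{theorem}\label{thm:mc}
$\SXF$ is model complete.
\end{theorem}

\begin{proof}
Let $M\subseteq N$ be models. By Proposition~\ref{prop:models}, they are full premodels satisfying (E). By Robinson's test, it is enough to prove that $M$ is e.c.\ in $N$.

We first show that $N/M$ is regular. Suppose $N$ contains a proper finite extension $M'$ of $M$. Choose $c\in M$ with $\pi_1(c)=1$, and put $a=(c,1,\nu_{\pi_1})$. Then $N$ excludes $a$. The affine variety $R=\Res_{M'/M}((C_a)_{M'})$ is geometrically integral. By Fact~\ref{fact:weil}, $M(R)$ excludes every triple that $M$ excludes. So $E=M(R)$, with no new function values and no charts, is a blueprint. Applying (E) to the coordinate ring of $R$ gives a point of $R(M)=C_a(M')\subseteq C_a(N)$, a contradiction.

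Now take an existential sentence over $M$ that is true in $N$. We may assume that it asserts the solvability of a finite system of polynomial equations over $M$ and equations $g(x_i)=x_l$. Let $A_0$ be the set of coordinates of a solution in $N$, and take a blueprint as in Lemma~\ref{lem:closing}. The homomorphism $M[A_0]\to M$ given by (E) takes this solution to a solution in $M$.
\end{proof}

Theorem~\ref{thm:exist} is now proved.

\section{Properties of $\SXF$}

We determine the completions and then remove the extra symbols. We use the standard fact that two algebraic extensions of $\Qq$ are isomorphic if the same integer polynomials have roots in both; see \cite[Lemma 4.8]{JY}.

\begin{theorem}\label{thm:completions}
If $M_1,M_2\models\SXF$ and $\Abs(M_1)\cong\Abs(M_2)$, then $M_1\equiv M_2$.
\end{theorem}

\begin{proof}
Identify both algebraic parts with $K_0$, and let $N=\Frac(M_1\otimes_{K_0}M_2)$. Then $\Abs(N)=K_0=M_1\cap M_2$. All functions in $\Lambda$ vanish on $K_0$, so we can extend them to $N$ by giving them the value $0$ outside $M_1\cup M_2$. The sheets of $N$ are those of $M_1$ together with those of $M_2$, and (P1), (P3) and (P4) hold. If $c\in M_i$ and $g(c)\ne0$, then $c\notin K_0$, so Lemma~\ref{lem:amalgam} gives (P2).

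Thus $N$ is a premodel. By Proposition~\ref{prop:generic} it extends to a model of $\SXF$. By Theorem~\ref{thm:mc}, that model is an elementary extension of both $M_1$ and $M_2$.
\end{proof}

\begin{lemma}\label{lem:definable}
Let $M\models\SXF$, let $g\in\Lambda$, and let $b,c\in M$ with $b\ne0$. Then $g(c)=b$ if and only if $M$ excludes $(c,b,\nu_g)$.
\end{lemma}

\begin{proof}
One direction is (P2). For the other, suppose $a=(c,b,\nu_g)$ is admissible and $g(c)\neq b$. Then $a$ differs from every triple $(c',g'(c'),\nu_{g'})$ occurring in (P2). By Proposition~\ref{prop:curves}(1), the field $M(C_a)$ still excludes all those triples. So this field, with no new function values and no charts, is a blueprint. By (E), $C_a(M)\neq\varnothing$.
\end{proof}

\begin{theorem}\label{thm:ring}
There is an $\Lring$-sentence $\sigma_\Theta$ whose models are exactly the underlying fields of the models of $\SXF_\Theta$. It has the following properties.
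\begin{enumerate}
\item Every model is a non-large field of characteristic $0$.
\item The algebraic parts of the models are exactly the algebraic extensions of $\Qq$ satisfying $\Theta$.
\item Two models are elementarily equivalent if and only if their algebraic parts are isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eta_g(c,b)$ be the $\Lring$-formula saying that $b\neq0$ and $(c,b,\nu_g)$ is excluded. By Lemma~\ref{lem:definable}, the graph of $g$ is defined in every model of $\SXF$ by
\[
\eta_g(c,b)\ \vee\ \big(b=0\wedge\neg\exists b'\,\eta_g(c,b')\big).
\]
Let $\sigma_\Theta$ say that these ten formulas define functions and that the resulting $\cL$-structure satisfies the finite set $\Phi(e)$. By Proposition~\ref{prop:finite}, it has the required models.

Every model excludes some $a$. The projective completion of $C_a$ then has only finitely many rational points, and it has the points $(\xi,0)$ for $\xi\in\Xi$. This gives (1). Part (2) is contained in Theorem~\ref{thm:exist}. Part (3) follows from Theorem~\ref{thm:completions} and the fact recalled before it.
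\end{proof}

\begin{corollary}\label{cor:main}
An algebraic extension $K_0/\Qq$ is the algebraic part of a finitely axiomatizable field if and only if the set of integer polynomials with a root in $K_0$ is decidable. In particular, there is an infinite finitely axiomatizable field, and its theory is decidable.
\end{corollary}

\begin{proof}
A finitely axiomatized complete theory is decidable, which gives necessity. Conversely, if the set is decidable, let $\Theta$ be the set of root conditions true in $K_0$. Then $\Theta$ is decidable, and $K_0$ is the only algebraic extension of $\Qq$ satisfying it, up to isomorphism. By Theorem~\ref{thm:ring}, $\sigma_\Theta$ is consistent and complete. For the last statement, take $K_0=\Qq$.
\end{proof}

\begin{corollary}\label{cor:degrees}
For every c.e.\ set $A\subseteq\Nn$, there is a consistent $\Lring$-sentence whose models are fields of characteristic $0$ and whose set of consequences is Turing equivalent to $A$.
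\end{corollary}

\begin{proof}
Let $p_0,p_1,\ldots$ be the primes. Let $\Theta$ say that $p_n$ is a square for each $n\in A$, and put $K_A=\Qq(\sqrt{p_n}:n\in A)$. By Theorem~\ref{thm:ring}(2), $n\in A$ if and only if $\sigma_\Theta\vdash\exists x\;x^2=p_n$.

Conversely, suppose we have an oracle for $A$. By Theorem~\ref{thm:ring}(3) and compactness, any given sentence is equivalent modulo $\sigma_\Theta$ to a root condition $\psi$. We can find $\psi$ by searching through proofs. Let $L$ be the splitting field of the polynomials in $\psi$. The truth of $\psi$ in a field $K_0\subseteq\Qq^{\alg}$ depends only on $K_0\cap L$. As $K_0$ ranges over the algebraic extensions of $K_A$, this intersection ranges over all fields between $K_A\cap L$ and $L$, because $K_A$ and $L$ are linearly disjoint over their intersection. So $\sigma_\Theta\vdash\psi$ if and only if $\psi$ holds in each of these finitely many number fields. Finally, $K_A\cap L$ is generated by the quadratic subfields of $L$ that lie in $K_A$, and the oracle tells us which these are.
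\end{proof}

\section{Potential generalizations of $\SXF$}

The construction leaves several directions open.
\begin{enumerate}
\item Is there an infinite finitely axiomatizable field of characteristic $p>0$? The programs and the counting argument do not depend on the characteristic in an essential way. Proposition~\ref{prop:curves} does, since Riemann--Hurwitz gives no control over inseparable maps.
\item Can a large field be finitely axiomatizable? By \cite{Tyr2}, it could not be PAC or PRC. Our way of defining functions makes the field non-large.
\item Can an infinite finitely axiomatizable field be model complete in $\Lring$, as the fields of \cite{JY} over $\Qq$ are? It would be enough to code the functions of $\Lambda$ by the presence of points instead of their absence. The obstacle is that each point occurring in $E$ would then force a function value, and Claim~\ref{claim:half} does not account for these values.
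\item Can an algebraic extension of $\Qq$ be finitely axiomatizable? In a model of $\SXF$, the non-empty $0$-definable set of cells consists entirely of transcendental elements.
\end{enumerate}

\end{document}
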